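# Global solutions of the three-dimensional compressible Navier–Stokes equations for small $L^p$ critical data, $2\le p<6$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence and uniqueness for the barotropic compressible Navier–Stokes equations on $\mathbb R^3$ when $\rho_0-1$ is small in $\dot B^{3/p-1}_{p,1}\cap\dot B^{3/p}_{p,1}$ and $u_0$ is small in $\dot B^{3/p-1}_{p,1}$, for every $2\le p<6$. For $p>2$, earlier results need a stronger assumption on the low frequencies.

## 1. Introduction

Consider on $\mathbb R^3$ the system
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla\mathcal P(\rho)=\mathcal Au. \tag{1.1}$$
Here $\mathcal A=\nu_0\Delta+(\nu-\nu_0)\nabla\operatorname{div}$ with constants $\nu_0,\nu>0$, and $\mathcal P$ is smooth, normalized by $\mathcal P'(1)=1$. Write $\rho=1+a$.

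**Known results.** The system is locally well posed for $(a_0,u_0)\in\dot B^{3/p}_{p,1}\times\dot B^{3/p-1}_{p,1}$ when $p<6$ [9], and ill posed there when $p\ge6$ [6, 14]. Global existence is known for data that are small in this space and whose low frequencies are also small as follows.

| Work | Low-frequency hypothesis | Range |
|---|---|---|
| Danchin [8] | $(a_0,u_0)\in\dot B^{1/2}_{2,1}$ | $p=2$ |
| Charve–Danchin [4], Chen–Miao–Zhang [5], Haspot [13] | $(a_0,u_0)\in\dot B^{1/2}_{2,1}$ | $2\le p\le4$ |
| Guo–Song–Yang [11] | $(a_0,\rho_0u_0)\in\dot B^{7/q-3}_{q,1}$ | $p<6$, suitable $q\in[2,p]$ |
| Chen–Guo [7] (November 2026) | $(a_0,\rho_0u_0)\in\dot B^{s}_{q,1}$, $s<\frac9{2q}-2$ | $p<6$, $2\le q\le p\le2q$, $q<\frac92$ |

These works leave open whether Danchin's global existence theorem holds with $L^2$ replaced by $L^p$ at all frequencies, as Cannone's theorem [3] does for incompressible flow. We show that it does, up to the ill-posedness threshold.

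**Theorem 1.** Let $2\le p<6$. There is $\varepsilon_0>0$ such that if
$$\|a_0\|_{\dot B^{3/p-1}_{p,1}\cap\dot B^{3/p}_{p,1}}+\|u_0\|_{\dot B^{3/p-1}_{p,1}}\le\varepsilon_0, \tag{1.2}$$
then (1.1) has a unique global solution with
$$a\in C\big([0,\infty);\dot B^{3/p-1}_{p,1}\cap\dot B^{3/p}_{p,1}\big),\qquad u\in C\big([0,\infty);\dot B^{3/p-1}_{p,1}\big)\cap L^1_{\rm loc}\big([0,\infty);\dot B^{3/p+1}_{p,1}\big).$$
Moreover $|a|\le\frac12$, and $\|a(t)\|_{L^\infty}+\|u\|_{L^2(t,t+1;L^\infty)}\le C(1+t)^{-c}$ for some $c>0$.

By Bernstein's inequality, each hypothesis in the table implies (1.2). For $p>2$ the converse fails. Take $g$ in $L^p$ but in no $L^q$ with $q<p$, with $\hat g$ supported in $1\le|\xi|\le2$. Then $a_0=0$, $u_0=\varepsilon\sum_{j\ge1}j^{-2}8^{-j}g(8^{-j}x)$ satisfies (1.2) for small $\varepsilon$, and none of the earlier hypotheses.

We do not claim that the norm in (1.2) stays bounded. Even the linear flow can amplify the $L^p$ norm at frequency $\lambda\ll1$ by $\lambda^{2/p-1}$ (see [7]).

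**Method.** Shou and Song [15] proved the analogous theorem for the Navier–Stokes–Poisson system. Their key observation is that the plasma phase is constant up to $O(|\xi|^2)$. Over the viscous lifetime $|\xi|^{-2}$ it therefore does not spoil the $L^p$ bounds of the heat kernel.

The acoustic phase $|\xi|$ is not flat. It becomes flat in the same sense if one restricts to a sector around a direction $\omega$, subtracts $\omega\cdot\xi$, and measures on a suitable box (Lemma 2). The boxes are the wave envelopes of Guth, Wang and Zhang [12]. This gives a norm that is controlled by $L^p$ and preserved by sound.

Section 3 reduces Theorem 1 to a statement on one dyadic time interval. Section 4 proves multilinear estimates in the envelope norm, and Section 5 uses them to solve a frequency-truncated system. Section 6 removes the truncation. A plain energy estimate is insufficient there, because $\int\|\nabla u\|_\infty\,dt$ can be large. We use conservation of wave action instead, a principle going back to [2].

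## 2. Preliminaries

Fix a smooth $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $D=-i\nabla$, $P_{\le\Lambda}=\chi(|D|/\Lambda)$, $P_{>\Lambda}=1-P_{\le\Lambda}$, and $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$ for dyadic $\lambda$. The *spectrum* of a function is its spatial Fourier support. We write $\xi^\circ=\xi/|\xi|$, and $\mathbb P$ is the Leray projector. In $L^qL^s$ the time norm is the outer one.

We use the standard product, composition, commutator, transport and heat estimates in Besov and Chemin–Lerner spaces [1].

**Local theory.** For $1<p<6$, $(a_0,u_0)\in\dot B^{3/p}_{p,1}\times\dot B^{3/p-1}_{p,1}$ and $\inf\rho_0>0$, there is a unique local solution that is continuous in this space and has $u\in L^1\dot B^{3/p+1}_{p,1}$ [9, Theorem 2]. The transport and heat estimates give the usual complements:

- The condition $a\in\dot B^{3/p-1}_{p,1}$ propagates.
- The solution continues as long as $|a|\le\frac12$ and its Chemin–Lerner norms stay bounded.
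- For each $T$, sufficiently small data give a solution on $[0,T]$ of size at most $C_T$ times the data.

**Reduction to $p\ge5$.** Let $2\le p<5$, and suppose the theorem is known for the exponent $5$. Our proof also makes $\sup_t\|a\|_{\dot B^{3/5}_{5,1}}$ as small as we wish. With $I(a)=a/(1+a)$, Bony's decomposition gives
$$\|I(a)\mathcal Au\|_{\dot B^{3/p-1}_{p,1}}\lesssim\|a\|_{\dot B^{3/5}_{5,1}}\|u\|_{\dot B^{3/p+1}_{p,1}}+\|u\|_{\dot B^{8/5}_{5,1}}\|a\|_{\dot B^{3/p}_{p,1}},$$
$$\|u\cdot\nabla u\|_{\dot B^{3/p-1}_{p,1}}\lesssim\|u\|_{\dot B^{8/5}_{5,1}}\|u\|_{\dot B^{3/p-1}_{p,1}}+\|u\|_\infty\|u\|_{\dot B^{3/p}_{p,1}}.$$
The transport and heat estimates and Gronwall's lemma then keep the $p$-norms finite on bounded intervals. So from now on $5\le p<6$.

**Parameters.** Put
$$\sigma=\frac3p=\frac12+\kappa,\qquad\delta=\frac{\kappa^2}{20},\qquad\frac1r=\frac1p+\frac16 .$$
Thus $0<\kappa\le\frac1{10}$ and $p/2<r<3$. For a large power of two $N$, put
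$$\lambda_0=N^{-1+\kappa/10},\qquad k_0=N^\epsilon,\qquad k_{j+1}=k_j^2\quad(0\le j\le3).$$
We choose, in this order, a large $M$, an integer $d\gg M/\delta$, a small $\epsilon$, a small $\eta$, and a lower bound for $N$.

Constants in $\lesssim$ are independent of $N$ and $\eta$. The notation $A\lessapprox B$ means $A\lesssim k_0^CB$ with an exponent $C$ independent of $\epsilon$; it absorbs logarithms. In an expression $N^C$, the exponent is independent of $M$, $d$ and $\epsilon$.

**Rescaling.** The solution *at scale $N$* is $U(t,x)=(a,u)(Nt,Nx)$. It solves
$$\partial_tU+\mathcal LU=F(U),\qquad\mathcal LU=\big(\operatorname{div}u,\ \nabla a-N^{-1}\mathcal Au\big), \tag{2.1}$$
$$F(U)=-\Big(\operatorname{div}(au),\ \nabla\big(\tfrac12u\cdot u+H(a)\big)+\Omega\times u+N^{-1}I(a)\mathcal Au\Big).$$
Here $\Omega=\operatorname{curl}u$, $H(0)=0$ and $H'(a)=\mathcal P'(1+a)/(1+a)-1$. Let $F^d$ be $F$ with $H$ and $I$ replaced by their Taylor polynomials $H^d$ and $I^d$ of degree $d$.

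Using inhomogeneous spaces, put $\mathbb B=B^\sigma_{p,1}\times B^{\sigma-1}_{p,1}$ and
$$\|U\|_{\mathcal E}=\|U\|_{\widetilde L^\infty\mathbb B}+\|U\|_{L^1(B^\sigma_{p,1}\times B^{\sigma+1}_{p,1})}.$$
Since $2\sigma>1$,
$$\|fg\|_{B^{\sigma-1}_{p,1}\cap B^{\sigma-1}_{p/2,1}}\lesssim\|f\|_{B^\sigma_{p,1}}\|g\|_{B^{\sigma-1}_{p,1}},\qquad P_{\le1}L^{p/2}\subset\dot B^{\sigma-1}_{p,1}. \tag{2.2}$$
By Duhamel's formula, a bound in $\mathcal E$ together with $|a|\le\frac12$ is therefore enough to continue the solution.

**The linear flow.** Let $S(t)=e^{-t\mathcal L}$. Its symbol is a contraction. By Duhamel's formula, its $j$-th $\xi$-derivatives are $O(N^j)$ for $t,|\xi|\lesssim N$. Hence
$$\|S(t)P_{\le\Lambda}\|_{L^q\to L^q}\lesssim(1+N\Lambda)^2\qquad(0\le t\le N,\ \Lambda\le N). \tag{2.3}$$

For $0<|\xi|\ll N$ the symbol of $\mathcal L$ has spectral projections $\Pi_0(a,u)=(0,\mathbb Pu)$ and $\Pi_\pm$, with
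$$S(t)\Pi_0=e^{\nu_0t\Delta/N}\Pi_0,\qquad S(t)\Pi_\pm=e^{\mp it|D|}e^{tn_\pm(D)}\Pi_\pm,$$
$$n_\pm(\xi)=-\frac{\nu|\xi|^2}{2N}\pm i|\xi|\Big(1-\sqrt{1-\nu^2|\xi|^2/4N^2}\Big).$$
On each dyadic shell $|\xi|\sim\lambda\lesssim k_4$, and for $0\le t\le N$, the multipliers $\Pi_\pm$, $e^{tn_\pm}$ and $Nn_\pm$ have kernels of $L^1$ norm $\lessapprox1$.

## 3. The envelope norm and the reduction to one step

For a parallelepiped $R$, tile the space by its translates $R'$ and put
$$\|f\|_{\ell^qL^2(R)}=\Big(\sum_{R'}\|f\|^q_{L^2(R')}\Big)^{1/q}.$$
We use three elementary facts.

**(A1)** These norms are translation invariant up to constants, so convolution with an $L^1$ kernel is bounded. By Hölder's inequality, $\|f\|_{\ell^pL^2(R)}\le|R|^{1/2-1/p}\|f\|_p$. If $R\subset C\tilde R$, then
$$\|f\|_{\ell^pL^2(R)}\lesssim\|f\|_{\ell^pL^2(\tilde R)}\lesssim(|\tilde R|/|R|)^{1/2-1/p}\|f\|_{\ell^pL^2(R)}.$$
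For the dual exponent $p'$ the first inequality is reversed.

**(A2)** Take coordinates in which $R$ is the unit cube. If a symbol has bounded derivatives up to order $10$ in the dual coordinates, the multiplier has norm $O(\langle\operatorname{dist}(R',R'')\rangle^{-10})$ from $L^2(R')$ to $L^2(R'')$. To see this, commute it with the coordinate functions. The multiplier is thus bounded on every $\ell^qL^2(R)$.

**(A3)** In the same coordinates, take a real Schwartz function $\phi$ with $\int\phi^2=1$, $|\phi|\gtrsim1$ on the unit cube, and $\hat\phi$ supported in a small ball. By Poisson summation, its translates satisfy $\sum_{R'}\phi_{R'}^2=1$.

A *sector* is a triple $\Gamma=(\lambda,\alpha,\omega)$ with $\lambda\le4k_4$ dyadic, $0<\alpha\le1$, $\omega\in S^2$, and
$$h:=\lambda\alpha^2\ge1/N.$$
Put $P^\pm_\Gamma=\chi(|{\pm}\xi^\circ-\omega|/2\alpha)P_\lambda$. For $\alpha=1$ this is $P_\lambda$.

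Let $|f|_{\alpha,\omega}$ be the $\ell^pL^2$ norm for an $N\alpha^2\times N\alpha\times N\alpha$ box whose first side is along $\omega$. Define
$$\|f\|_{\mathcal Z}=\sup_\Gamma h^{-1/2}\,|P^+_\Gamma f|_{\alpha,\omega}.$$
By (A1), and since $p\ge4$,
$$|f|_{\alpha,\omega}\le N^{1-\kappa}\alpha\|f\|_p. \tag{3.1}$$

**Lemma 2 (flatness).** In the coordinates dual to this box, the symbol of $P_\Gamma^\pm$ and the function $N(\pm|\xi|-\omega\cdot\xi)$ have bounded derivatives of each positive order near the support of $P^\pm_\Gamma$. Consequently $\|S(t)(1-\Pi_0)f\|_{\mathcal Z}\lessapprox\|f\|_{\mathcal Z}$ for $0\le t\le N$.

*Proof.* Write $\pm\xi=\lambda(s\omega+\alpha s')$ with $s'\perp\omega$. The function equals
$$\pm Nh\cdot\alpha^{-2}\big(\sqrt{s^2+\alpha^2|s'|^2}-s\big).$$
The second factor and the cutoff are uniformly smooth in $(s,s')$. The dual coordinates are $\pm Nh(s,s')$, and $Nh\ge1$. This proves the first claim. So on the sector, $e^{\mp it|D|}$ is translation by $t\omega$ composed with a multiplier covered by (A2). ∎

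For $f$ with spectrum in $|\xi|\le2k_4$, put
$$\|f\|_{\mathcal D}=N\|\Pi_0f\|_p+N^{5/4}\|P_{\le\lambda_0}(1-\Pi_0)f\|_p+N^{5\delta/4}\|P_{>\lambda_0}(1-\Pi_0)f\|_{\mathcal Z}.$$

**Proposition 3 (one step).** Let $U(0)$ belong to the data space of Theorem 1 and satisfy
$$\|P_{\le k_3}U(0)\|_{\mathcal D}\le\eta,\qquad\|P_{>k_0}U(0)\|_{\mathbb B}\le N^{-M}. \tag{3.2}$$
Then the solution of (2.1) exists on $[0,N]$ and has the following properties.

(a) $\|U-\bar U\|_{\mathcal E}\le N^{-10}$ for some $\bar U$ with $\|\bar U\|_{L^\infty B^\sigma_{p,1}}\le N^{-\delta/2}$.

(b) $\|P_{>k_0/4}U(N)\|_{\mathbb B}\le N^{-M-1}$.

(c) At frequencies $|\xi|<k_4$ we have $U(N)-S(N)U(0)=G^0+G^1+G^2$. Here $\Pi_0G^0=G^0$, $\Pi_0G^1=0$, $G^1$ has spectrum in $|\xi|\ge\lambda_0$, and
$$\|G^0\|_{L^r\cap L^p}\lesssim\eta^2/N,\qquad\|G^1\|_{\mathcal Z}\le N^{-3\delta/2},\qquad\|G^2\|_{\dot B^{\sigma-1}_{p,\infty}}\lesssim N^{-1-\delta}.$$

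### Proof of Theorem 1 from Proposition 3

Let $N_n=2^nN_0$ and $T_n=N_n^2/3$. The interval $[T_n,T_{n+1}]$ has length $N_n$ at scale $N_n$. We prove by induction that the solution at time $T_n$ satisfies (3.2) at scale $N=N_n$.

For $n=0$ this follows from the local theory, if $\varepsilon_0$ is small depending on $N_0$. For $n\ge1$, the second condition in (3.2) follows from (b). For the first, iterate (c). In the original variables, at the frequencies concerned,
$$U(T_n)=S(T_n-T_0)U(T_0)+\sum_{j<n}S(T_n-T_{j+1})(G_j^0+G_j^1+G_j^2).$$
At scale $N$, each term has been propagated for a time $\sim N$, except those with $j=n-1$, which have not been propagated.

*The terms $g=U(T_0)$ and $g=G^2_j$.* Let $A$ be the $\dot B^{\sigma-1}_{p,\infty}$ norm of $g$ in the original variables. For $G_j^2$ we have $A\lesssim N_j^{-\delta}$. At scale $N$,
$$\|P_\lambda g\|_p\le AN^{-1}\lambda^{1/2-\kappa}.$$
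After propagation, the three parts of $g$ are bounded as follows.

- The $\Pi_0$ part has $L^p$ norm $\lesssim A/N$, by heat decay. If $j=n-1$, the norm is $\lessapprox A/N$.
- The acoustic part below $\lambda_0$ has $L^p$ norm $\lesssim AN^{\kappa/5-1}\lambda_0^{1/2-\kappa}\le AN^{-4/3}$, by (2.3).
- The remaining part has $\mathcal Z$ norm $\lessapprox A(N\lambda_0)^{-\kappa}=AN^{-2\delta}$, by (3.1) and Lemma 2.

*The terms $G_j^0$.* In the original variables $\|G^0_j\|_r\lesssim\eta^2N_j^\kappa$, and the heat flow maps $L^r$ to $L^p$ with norm $\lesssim N^{-1/2}$. The contribution to the $\mathcal D$ norm is therefore $\lesssim\eta^2(N_j/N)^\kappa$. For $j=n-1$, use the $L^p$ bound directly.

*The terms $G_j^1$.* They have no spectrum below $2\lambda_0$ at scale $N$. In the original variables, the $\mathcal Z$ norm at scale $N$ is
$$\sup_{\lambda\alpha^2\ge N^{-2}}N^{-2}(\lambda\alpha^2)^{-1/2}\|P^+_\Gamma f\|_{\ell^pL^2(N^2\alpha^2\times N^2\alpha\times N^2\alpha)}.$$
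Compare a given sector with the sector at scale $N_j$ of aperture
$$\alpha'=\min\big(1,\,2\max(\alpha,N_j^{-1}\lambda^{-1/2})\big).$$
Its box lies in a constant multiple of the given box. By (A1), changing boxes costs at most a constant times
$$\big((N/N_j)^6(\alpha/\alpha')^4\big)^{1/2-1/p}\le(N/N_j)^{2-2\kappa}\,\alpha/\alpha'.$$
Thus $G_j^1$ has $\mathcal Z$ norm $\lesssim(N_j/N)^{2\kappa}N_j^{-3\delta/2}$ at scale $N$. By Lemma 2, the propagated sum is $\lessapprox N^{-3\delta/2}$.

Altogether, the $\mathcal D$ norm is at most $C\big(C_{T_0}\varepsilon_0+\eta^2+N_0^{-\delta/8}\big)$. This is at most $\eta$ if we choose $\eta$ small, then $N_0$ large, then $\varepsilon_0$ small. The induction closes.

Part (a) gives the decay and the smallness of $\sup_t\|a\|_{\dot B^\sigma_{p,1}}$. Uniqueness is part of the local theory. ∎

The rest of the paper proves Proposition 3.

## 4. Estimates for sound waves

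Let $\|F\|_{\alpha,\omega}$ be the space-time $\ell^pL^2$ norm for the *plank* obtained by moving the box of Section 3 with velocity $\omega$ for a time $N$. Let $\|F\|_\square$ be the norm for space-time cubes of side $N$. By (A1) and Minkowski's inequality,
$$\|F\|_{\alpha,\omega}\lesssim\|F\|_\square,\qquad\|F\|_{\alpha,\omega}\lesssim\big\||F(t)|_{\alpha,\omega}\big\|_{L^2_t}. \tag{4.1}$$

Fix a sign and write $P_\Gamma=P_\Gamma^\pm$. Call $\pm\xi^\circ$ the *direction* and $m=\tau\pm|\xi|$ the *modulation*. We decompose in modulation, as in the spaces of Bourgain and Klainerman–Machedon. Let $Q_{\le\mu}$ have symbol $\chi(|m|/\mu)$. For dyadic $\mu\in[1/N,N]$ put $Q_\mu=Q_{\le\mu}-Q_{\le\mu/2}$, except that $Q_{1/N}=Q_{\le1/N}$ and $Q_N=1-Q_{\le N/2}$.

Let $T_su(t)=e^{\mp is|D|}u(t-s)$, which has symbol $e^{-ism}$. By Lemma 2, on the sector $\Gamma$ the function $Nm$ has bounded derivatives of positive order in the coordinates dual to the plank. Hence, on that sector, $P_\Gamma$, $Q_{\le\mu}$ and $\langle s/N\rangle^{-10}T_s$ are bounded in all $\ell^qL^2$ plank norms.

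A function has *type* $(\lambda,\alpha,\omega,\mu)$ if $(\lambda,\alpha,\omega)$ is a sector, $\mu\ge1/N$, and for one of the signs its Fourier transform is supported where
$$|\xi|\sim\lambda,\qquad|{\pm}\xi^\circ-\omega|\lesssim\alpha,\qquad|m|\lesssim\mu.$$
Let $R$ be a $(\gamma,\omega)$-plank with $\gamma\ge\alpha$. By Lemma 2, multiplication by $\phi_R$ preserves the type, and it moves directions by at most a small multiple of $\alpha$.

Let $u$ be defined on $[0,N]$, extended by zero, with spectrum in $\lambda_0\le|\xi|\le2k_4$. Define
$$\|u\|_{X^\pm}=\sup_t\|u(t)\|_{\mathcal Z}+\sup_{\Gamma,\ 0<s\le N}(1+hs)^{-1/2}\|P_\Gamma(1-T_s)u\|_{\alpha,\omega}.$$
For $F$ on $[0,N]$, also extended by zero, define
$$\|F\|_{Y^\pm}=\|F\|_\square+\sup_{\Gamma,\ 1/N\le\mu\le N}\big(\mu(\mu+h)\big)^{-1/2}\|Q_{\le\mu}P_\Gamma F\|_{\alpha,\omega}.$$

**Lemma 4.**

(a) Multiplication by the indicator of a time interval is bounded on $X^\pm$. So is $1_{[0,N]}T_s$ for $0\le s\le N$.

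(b) $\|Q_\mu P_\Gamma u\|_{\alpha,\omega}\lesssim(1+h/\mu)^{1/2}\|u\|_{X^\pm}$.

(c) Let $n=n_\pm+e\cdot\xi/N$ with $e\in\mathbb R^3$, $|e|\le1$. If $(\partial_t\pm i|D|-n(D))u=F$ on $[0,N]$, then
$$\|u\|_{X^\pm}\lessapprox\|u(0)\|_{\mathcal Z}+\sup_t\|1_{[0,t]}F\|_{Y^\pm}.$$

*Proof.* (a) A time cutoff commutes with $1-T_s$ up to terms supported on a set of times of measure $O(s)$. By (4.1), these cost $(sh)^{1/2}\sup_t\|u(t)\|_{\mathcal Z}$. The second claim follows because the shifts commute with each other and are bounded.

(b) We have $\|P_\Gamma u\|_{\alpha,\omega}\lesssim(Nh)^{1/2}\|u\|_{X^\pm}$, which settles $\mu=1/N$. Together with the definition, it also gives, for all real $s$,
$$\|P_\Gamma(1-T_s)u\|_{\alpha,\omega}\lesssim(1+h|s|)^{1/2}\langle s/N\rangle^{10}\|u\|_{X^\pm}.$$
Now use $1-Q_{\le\mu}=\int\mu K(\mu s)(1-T_s)\,ds$, where $K$ is a Schwartz function.

(c) First take $n=0$. For $s\le2N$, put $A_s=\int_0^sT_{s'}\,ds'$. Its symbol and the derivatives of its symbol in $Nm$ are $O(\min(s,1/|m|))$. So
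$$\|A_sP_\Gamma F\|_{\alpha,\omega}\lesssim\sum_\mu\min(s,\mu^{-1})\big(\mu(\mu+h)\big)^{1/2}\|F\|_{Y^\pm}\lessapprox(1+hs)^{1/2}\|F\|_{Y^\pm}. \tag{4.2}$$

Put $g=\int_0^te^{\pm is|D|}F(s)\,ds$. For $t'\in[N,2N]$ we have $g=e^{\pm it'|D|}\big(A_{2N}1_{[0,t]}F\big)(t')$. Average over $t'$, and use the off-diagonal bounds of (A2) and Cauchy–Schwarz in $t'$. This gives
$$|P_\Gamma g|_{\alpha,\omega}\lesssim N^{-1/2}\|A_{2N}P_\Gamma1_{[0,t]}F\|_{\alpha,\omega}\lessapprox h^{1/2}\|1_{[0,t]}F\|_{Y^\pm},$$
which bounds $\|u(t)\|_{\mathcal Z}$. For $t\in[s,N]$ we have $(1-T_s)u=A_sF$, so (4.2) applies. The other times are handled as in (a).

For general $n$, let $u^0$ be the solution with $n=0$ and the same data and force. On $[0,N]$,
$$u=u^0+\int_0^Nn(D)e^{sn(D)}T_su^0\,ds.$$
The claim follows from (a). ∎

For the rest of this section, $u,u_1,u_2,u_3$ have norm at most $1$ in $X^+$ or $X^-$, with arbitrary signs. There are $O(\log N)$ dyadic values of each frequency, angle and modulation, so these may be fixed one at a time. Let $\mathcal C_j=N(j+[0,1]^3)$ for $j\in\mathbb Z^3$.

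**Lemma 5.** For $p\le q\le\infty$,
$$\Big\|\|u\|_{L^2_tL^\infty_x(\mathcal C_j)}\Big\|_{\ell^p_j}\lessapprox1,\qquad\|P_\lambda u\|_{L^\infty_tL^q_x}+\|P_\lambda u\|_{L^q_xL^2_t}\lessapprox\lambda^{3/2-3/q}.$$
Consequently $\|u_1u_2\|_\square\lessapprox1$.

*Proof.* The $L^\infty_tL^q_x$ bound is Bernstein's inequality on each cube.

Let $w_R=\phi_RQ_\mu P_\lambda u$, where $R$ is a plank with $\alpha=1$, and let $\mu'=\min(\mu,\lambda)$. By Lemma 4(b), the $\ell^p_R$ norm of $\mu'^{1/2}\|w_R\|_2$ is $\lesssim\lambda^{1/2}$.

The dispersive bound $\lambda^3(1+\lambda|t|)^{-1}$ and a $TT^*$ argument give
$$\|e^{\mp it|D|}P_\lambda f\|_{L^2([0,N];L^\infty)}\lessapprox\lambda\|f\|_2.$$
Integrating over modulations, or using Bernstein's inequality if $\mu\ge\lambda$, we get $\|w_R\|_{L^2([0,N];L^\infty)}\lessapprox\lambda\mu'^{1/2}\|w_R\|_2$.

For fixed $\tau$, $\hat w_R$ is supported in a shell of radius $\sim\lambda$ and thickness $O(\mu')$. Plancherel in $t$, Minkowski's inequality and the Stein–Tomas inequality $\|\widehat{g\,dS}\|_{L^q}\lesssim\|g\|_{L^2(S^2)}$ for $q\ge4$ give
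$$\|w_R\|_{L^q_xL^2_t}\lesssim\lambda^{1-3/q}\mu'^{1/2}\|w_R\|_2.$$
Summing in $R$ proves the bounds. For the product, use $L^2L^\infty\times L^\infty L^2$ on each cube. ∎

The next proof uses Tataru's decomposition into plane waves [16].

**Lemma 6.** Let $u'=Q_{\mu_1}P_{\lambda_1}u$, and let $w\in L^2$ have type $(\lambda,\alpha,\omega,\mu)$. Then
$$\|u'w\|_2\lessapprox\lambda_1^{1/2}\lambda\alpha\mu^{1/2}\|w\|_2. \tag{4.3}$$
Also, $\|u'\|_{L^2(R)}\lessapprox N^{1/2}\alpha$ for every $(\alpha,\omega)$-plank $R$.

*Proof.* For $\theta\in S^2$, put $\operatorname{Tr}_\theta f=\sup_c\|f\|_{L^2(\{x\cdot\theta-t=c\})}$.

*A trace bound.* Suppose that $f$ has frequency $\sim\lambda_1$ and modulation $\lesssim\mu_1$. Fix $\tau+\theta\cdot\xi$ and the part of $\xi$ orthogonal to $\theta$. Then $m$ is a monotone function of $\theta\cdot\xi$, with derivative $-\frac12|{\pm}\xi^\circ-\theta|^2$. On each dyadic range of the angle, $\theta\cdot\xi$ is therefore confined to a set of measure $\lesssim\min(\lambda_1,\mu_1|{\pm}\xi^\circ-\theta|^{-2})$. Cauchy–Schwarz in $\theta\cdot\xi$ gives
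$$(\operatorname{Tr}_\theta f)^2\lessapprox\int|\hat f|^2\min\big(\lambda_1,\ \mu_1|{\pm}\xi^\circ-\theta|^{-2}\big). \tag{4.4}$$
If $\mu_1=N$, no restriction on the modulation is needed.

*Plane waves.* In polar coordinates,
$$w=\iint e^{imt}w_{m,\theta}(x\cdot\theta-t)\,d\theta\,dm,\qquad\iint\|w_{m,\theta}\|^2_{L^2(\mathbb R)}\,d\theta\,dm\sim\lambda^2\|w\|_2^2.$$
Hence
$$\|fw\|_2\lesssim\lambda\mu^{1/2}\|w\|_2\Big(\int_{|\theta-\omega|\lesssim\alpha}(\operatorname{Tr}_\theta f)^2\,d\theta\Big)^{1/2}. \tag{4.5}$$

*Angular decomposition.* Write $u'=\sum u_\gamma$ over dyadic $\gamma\in[\gamma_0,1]$, where $\gamma_0\sim\max(\alpha,(N\lambda_1)^{-1/2})$. The directions of $u_\gamma$ are at distance $\sim\gamma$ from $\omega$, or at distance $\lesssim\gamma$ if $\gamma=\gamma_0$. For a $(\gamma,\omega)$-plank $R'$, put $f=\phi_{R'}u_\gamma$. Lemma 4(b) gives $\|f\|_2^2\lesssim1+\lambda_1\gamma^2/\mu_1$. By (4.4),
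$$\int_{|\theta-\omega|\lesssim\alpha}(\operatorname{Tr}_\theta f)^2\,d\theta\lessapprox\alpha^2\min(\lambda_1,\mu_1/\gamma^2)\|f\|_2^2\lesssim\alpha^2\lambda_1.$$
There are three cases in the first inequality. If $\gamma\lesssim\alpha$, integrate the weight in (4.4), losing a logarithm. If $\gamma\sim(N\lambda_1)^{-1/2}$, then $\mu_1/\gamma^2\gtrsim\lambda_1$. Otherwise $|{\pm}\xi^\circ-\theta|\sim\gamma$.

Apply (4.5) to $f$ and $\phi_{R'}w$, square, and sum over $R'$. This proves (4.3).

For the last claim, note that $N\alpha^2\ge1/(4k_4)$. The piece $u_{\gamma_0}$ contributes $\lesssim(1+N\lambda_1\gamma_0^2)^{1/2}\lessapprox N^{1/2}\alpha$. For the other pieces, (4.4) gives $\operatorname{Tr}_\omega f\lessapprox1$. The plank $R$ has thickness $N\alpha^2$ and meets $O(1)$ planks $R'$, so the claim follows. ∎

**Lemma 7.** Let $V_1,V_2$ have spectrum in $|\xi|\le2k_4$ and satisfy $\|V_i\|_{L^\infty L^p}\le1/N$. Let $Y=Y^\pm$.

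(a) $\|\nabla(u_1u_2)\|_Y+N^{-1}\|u_1u_2\|_Y\lessapprox1$.

(b) If $|F|\le|u_1u_2u_3|$, then $\|F\|_Y\lessapprox1$.

(c) If $|F|\le|V_1u_1|$ or $|F|\le|V_1V_2|$, then $\|F\|_Y\lessapprox N^{-\kappa}$.

*Proof.* The bounds for $\|\cdot\|_\square$ follow from Lemma 5, (3.1), (4.1) and $\|V_i\|_\infty\lessapprox1/N$. For the rest of the norm we use duality. We test against $w$ of type $(\lambda_3,\alpha,\omega,\mu_3)$ whose $\ell^{p'}L^2$ plank norm is $1$. Put $h=\lambda_3\alpha^2$.

(b) By (4.3),
$$\int|Fw|\lesssim\sum_R\|u_1u_2\|_{L^2(R)}\|u_3\phi_Rw\|_2\lessapprox\lambda_3\alpha\mu_3^{1/2}\lessapprox(h\mu_3)^{1/2}.$$

(c) Lemma 6 and $\mu_3\ge1/N$ give
$$\|u_1w\|_{L^1(R)}\lessapprox N\alpha\mu_3^{1/2}\|\phi_Rw\|_2,\qquad\|u_1w\|_{L^2(R)}\lessapprox\lambda_3\alpha\mu_3^{1/2}\|\phi_Rw\|_2.$$
Interpolating and summing in $R$ gives $\|u_1w\|_{L^{p'}_{t,x}}\lessapprox N^{1-2/p}\lambda_3^{2/p}\alpha\mu_3^{1/2}$. Since $\|V_1\|_{L^p_{t,x}}\le N^{1/p-1}$ and $\lambda_3\ge1/N$,
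$$\int|V_1u_1w|\lessapprox N^{-1/p}\lambda_3^{2/p-1/2}(h\mu_3)^{1/2}\le N^{-\kappa}(h\mu_3)^{1/2}.$$

If $|F|\le|V_1V_2|$, use (4.1), (3.1) and Bernstein's inequality from $L^{p/2}$:
$$\|P_\Gamma F\|_{\alpha,\omega}\lesssim N^{3/2-\kappa}\alpha\lambda_3^\sigma N^{-2}\lessapprox N^{-\kappa}(h/N)^{1/2}.$$

(a) Since $1/N\le\lambda_3$, it suffices to prove
$$\lambda_3\Big|\int u_1u_2w\Big|\lessapprox\big(\mu_3(\mu_3+h)\big)^{1/2}. \tag{4.6}$$
If $\mu_3\ge\lambda_3$, this follows from Lemma 5. If $h<\mu_3<\lambda_3$, enlarge $\alpha$ until $h=\mu_3$; by (A1), the norm of $w$ stays bounded. So assume $\mu_3\le h$.

Replace $u_i$ by $Q_{\mu_i}P_{\lambda_i}u_i$ for $i=1,2$, and put
$$\lambda=\min(\lambda_1,\lambda_2,\lambda_3),\qquad\mu=\max(\mu_1,\mu_2,\mu_3),\qquad\beta=\min\big(1,(\mu/\lambda)^{1/2}\big).$$

*Interacting directions lie within $O(\beta)$ of each other.* To see this, let $\beta<1$ and write $\xi_i=r_i\theta_i$, where $\theta_i$ is the direction and $r_i=\pm|\xi_i|$. Then $\sum r_i\theta_i=0$ and $|\sum r_i|\lesssim\mu$. Thus
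$$|r_1r_2|\,|\theta_1-\theta_2|^2=\big|(r_1+r_2)^2-r_3^2\big|\lesssim\mu\max(\lambda_1,\lambda_2),$$
and likewise for the other pairs.

If $\mu>\mu_3$, label the inputs so that $\mu_2=\mu$. Otherwise label them so that $\lambda_2\le\lambda_1$. We may restrict $u_2$ to the sector $(\lambda_2,\gamma,\omega)$, where $\gamma=\min(1,C\max(\alpha,\beta))$. Summing over $(\gamma,\omega)$-planks, and using Lemma 4(b),
$$\int u_1u_2w=\sum_R\int u_1(\phi_Ru_2)(\phi_Rw),\qquad\sum_R\|\phi_Ru_2\|_2\|\phi_Rw\|_2\lesssim\Big(1+\frac{\lambda_2\gamma^2}{\mu_2}\Big)^{1/2}.$$
Split $\phi_Ru_2$ and $\phi_Rw$ orthogonally into caps of directions of radius $\beta$. Each cap of one function interacts with $O(1)$ caps of the other. Since $\beta^2\ge1/(N\lambda)$, Lemma 6 applies to these pieces.

*Case $\mu=\mu_2>\mu_3$.* Apply (4.3) to $u_1$ and the pieces of $\phi_Rw$, whose aperture is $\min(\alpha,\beta)$. Cauchy–Schwarz over the caps gives
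$$\Big|\int u_1u_2w\Big|\lessapprox\lambda_1^{1/2}\lambda_3\min(\alpha,\beta)\,\mu_3^{1/2}\Big(1+\frac{\lambda_2\gamma^2}\mu\Big)^{1/2}\lesssim\Big(\frac{\lambda_1\lambda_2\lambda_3}\lambda\Big)^{1/2}(h\mu_3)^{1/2}.$$
The prefactor is $\lessapprox1$, which gives (4.6).

*Case $\mu=\mu_3$.* Now $\gamma^2\lesssim h/\lambda$. Apply (4.3) to $u_1$ and the pieces of $\phi_Ru_2$:
$$\Big|\int u_1u_2w\Big|\lessapprox\lambda_1^{1/2}\lambda_2\beta\,(\mu_2+\lambda_2\gamma^2)^{1/2}\lesssim\frac{\lambda_1^{1/2}\lambda_2^{3/2}}\lambda(h\mu_3)^{1/2}.$$
Here $\lambda=\min(\lambda_2,\lambda_3)$, so $\lambda_2\lambda_3/\lambda\lessapprox1$. This gives (4.6). ∎

## 5. The truncated system

We now solve, on $[0,N]$,
$$\partial_t\bar U+\mathcal L\bar U=P_{\le k_4}F^d(\bar U),\qquad\bar U(0)=f. \tag{5.1}$$
This is an ordinary differential equation in the space of $L^p$ functions with spectrum in $|\xi|\le2k_4$. Its solutions are therefore unique, and real for real data.

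For such functions, write $U=v+y+z^++z^-$, where
$$v=\Pi_0U,\qquad y=P_{\le\lambda_0}(1-\Pi_0)U,\qquad z^\pm=P_{>\lambda_0}\Pi_\pm U.$$
To obtain analyticity we use complex translations, as in [10]. For $e\in\mathbb R^3$ with $|e|\le1$, let $\partial_t^e=\partial_t-N^{-1}e\cdot D$, which obeys the Leibniz rule. Let $S^e(t)=e^{te\cdot D/N}S(t)$. With $\mathcal J=\nabla\Delta^{-1}P_{>\lambda_0}$, define
$$\begin{aligned}\|U\|_{\mathcal Y^e}={}&N\|v\|_{L^\infty L^p}+N\|\partial_t^ev\|_{L^p_xL^2_t}+N^{1+\delta}\|y\|_{L^\infty L^p}\\&+N^\delta\sum_\pm\|z^\pm\|_{X^\pm}+N^\delta\|\mathcal J(\partial^e_ta+\operatorname{div}u)\|_{L^r_xL^1_t}.\end{aligned}$$
Put $\mathcal Y=\mathcal Y^0$ and
$$\Phi^e(U)=\int_0^tS^e(t-s)P_{\le k_4}F^d(U(s))\,ds.$$

**Lemma 8.** We have $\|S^e(t)f\|_{\mathcal Y^e}\lesssim\|f\|_{\mathcal D}$. If $\|U\|_{\mathcal Y^e}\le1$, then each homogeneous part $\Psi$ of the polynomial $\Phi^e(U)$ satisfies $\|\Psi\|_{\mathcal Y^e}\lesssim1$. Moreover,
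$$\|\Pi_0\Psi\|_{L^\infty(L^r\cap L^p)}\lesssim N^{-1},\qquad\|P_{>\lambda_0}\Pi_\pm\Psi\|_{X^\pm}\lessapprox N^{-2\delta},$$
$$\|P_{\le\lambda_0}(1-\Pi_0)\Psi\|_{L^\infty\dot B^{\sigma-1}_{p,\infty}}\le N^{-1-\kappa/2}.$$

*Proof.* The linear bound follows from the heat kernel, (2.3) and Lemma 4(c). The last term of the norm vanishes for free solutions.

Let $\|U\|_{\mathcal Y^e}\le1$. Spatial derivatives cost $\lessapprox1$. By Lemma 5, for $p\le q\le\infty$,
$$\|U\|_{L^\infty_tL^q_x\cap L^q_xL^2_t}+\|\mathcal Ja\|_{L^\infty_tL^6_x\cap L^6_xL^2_t}\lessapprox N^{-\delta},\qquad\|\Omega\|_{L^\infty L^q}\lessapprox N^{-1}. \tag{5.2}$$
In particular, surplus factors in a monomial are bounded by $1$.

*The components $z^\pm$.* Expand each factor in $F^d$ as $(v+y)+z^++z^-$. The $z^\pm$ are curl free. So every quadratic term with two factors $z^\pm$ carries an outer derivative or a factor $N^{-1}$, and Lemma 7(a) applies. All other monomials fall under Lemma 7(b) or (c). Lemma 4(a) and (c) then give the bound $\lessapprox N^{-2\delta}+N^{-\kappa}$.

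*The component $y$.* Let $|\cdot|_*$ be the $\ell^pL^2$ norm over the cubes $\mathcal C_j$. Then $|U(t)|_*\lessapprox1$, and $|\Omega(t)|_*\lessapprox N^{-\kappa}$ by (3.1). Since $N\lambda_0\ge1$, the kernel bound for $P_{\le4\lambda_0}$ gives
$$\|P_{\le4\lambda_0}(g_1g_2)\|_{p/2}\lesssim\lambda_0^{2-2\kappa}|g_1|_*|g_2|_*.$$
Each term of $F^d$ has an outer derivative, a factor $\Omega$, or a factor $N^{-1}$. Each of these gains at least $N^{-\kappa}$. By Bernstein's inequality, for $\lambda\lesssim\lambda_0$,
$$\|P_\lambda P_{\le\lambda_0}F^d\|_{L^1L^p}\lessapprox\lambda^\sigma N^{1-\kappa}\lambda_0^{2-2\kappa}\lesssim\lambda^{1-\sigma}N^{-1-4\kappa/5}.$$
By (2.3), the semigroup costs $N^{\kappa/5}$. This proves the Besov bound. Summing in $\lambda$ gives the $L^p$ bound.

*The component $v$.* Its force is $-\mathbb PP_{\le k_4}\big(\Omega\times u+N^{-1}I^d(a)\mathcal Au\big)$, and $u=v+y_u+\mathcal J\operatorname{div}u$, where $y_u$ is the velocity part of $y$. Let $E(t)=e^{t(\nu_0\Delta+e\cdot D)/N}$.

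First, $\mathbb P(\Omega\times v)=\mathbb P\operatorname{div}(v\otimes v)$. As in Kato's argument, its Duhamel integral has $L^r\cap L^p$ norm
$$\lesssim N^{-2}\int_0^N(s/N)^{-(1+\sigma)/2}\,ds\lesssim N^{-1}.$$

Next, $\sup_{t\le N}$ of the modulus of the kernel of $E(t)P_{\le k_4}$ has $L^1$ norm $\lessapprox1$. So the Duhamel operator maps $L^r_xL^1_t$ to $L^\infty(L^r\cap L^p)$ with norm $\lessapprox1$. Write
$$\Omega\times\mathcal J\operatorname{div}u=-\partial_t^e(\Omega\times\mathcal Ja)+\partial_t^e\Omega\times\mathcal Ja+\Omega\times\mathcal J(\partial_t^ea+\operatorname{div}u).$$
By (5.2) and $\frac1r=\frac1p+\frac16$, the last two terms are $\lessapprox N^{-1-\delta}$ in $L^r_xL^1_t$. The same holds for $\Omega\times y_u$ and $N^{-1}I^d(a)\mathcal Au$.

For $g=\Omega\times\mathcal Ja$ we have $\|g\|_{L^\infty L^r}\lessapprox N^{-1-\delta}$, and
$$\int_0^tE(t-s)\partial^e_sg\,ds=g(t)-E(t)g(0)+\frac{\nu_0}N\int_0^tE(t-s)\Delta g\,ds.$$
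So this term also contributes $\lessapprox N^{-1-\delta}$.

*The time derivatives.* By (5.2), the force on $v$ is $\lessapprox N^{-1-\delta}$ in $L^p_xL^2_t$. The term $N^{-1}\Delta\Pi_0\Psi$ is $\lessapprox N^{-3/2}$ there. Finally, $\|\mathcal JP_{\le k_4}\operatorname{div}(au)\|_{L^r_xL^1_t}\lessapprox N^{-2\delta}$. ∎

**Corollary 9.** Let $\|f\|_{\mathcal D}\lesssim\eta$, with spectrum in $|\xi|\le2k$, where $1\le k\le k_3$. Then (5.1) has a solution with $\|\bar U\|_{\mathcal Y}\lesssim\eta$, and $f\mapsto\bar U$ is Lipschitz from $\mathcal D$ to $\mathcal Y$. The increment $\bar U(N)-S(N)f$ decomposes as in Proposition 3(c). For $\Lambda\ge1$,
$$\|P_{>\Lambda}\bar U(t)\|_p\le N^C\exp\big(-\tfrac12\Lambda(k^{-1}+t/N)\big). \tag{5.3}$$

*Proof.* By Lemma 8 and polarization, the derivative of $\Phi^e$ has norm $O(\eta)$ on balls of radius $O(\eta)$. The contraction principle with $e=0$ gives $\bar U$. The three bounds of Lemma 8 give the decomposition.

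Next apply the contraction principle in $\mathcal Y^e$ to the datum $e^{e\cdot D/k}f$, whose $\mathcal D$ norm is $O(\eta)$ by (A1). Complex translations respect products. By uniqueness, the solution is $e^{(k^{-1}+t/N)e\cdot D}\bar U(t)$, and this function is therefore bounded in $L^p$.

Let $e$ range over the six signed coordinate vectors. The cones $e\cdot\xi>|\xi|/2$ cover $\mathbb R^3\setminus\{0\}$. A partition of unity subordinate to them gives (5.3). ∎

## 6. Proof of Proposition 3

Let $\bar U$ solve (5.1) with $f=P_{\le k_3}U(0)$, and put $B=(a_B,u_B)=P_{\le k_1}\bar U$. Compare $\bar U$ with the solution whose datum is $P_{\le k_0}U(0)$. The Lipschitz bound, (3.2) and (5.3) give
$$\|\bar U-B\|_{L^\infty L^p}\le N^{C-M},\qquad\|B\|_{\mathcal Y}\lesssim\eta.$$
By (5.2), (5.3) and the choice of $d$, the defect $F(\bar U)-P_{\le k_4}F^d(\bar U)$ is $O(N^{-3M})$ in $L^\infty(W^{2,p/2}\cap W^{2,p})$.

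Let $\mathcal K$ be the linearization of $F^d$ at $B$. It shifts frequencies by $O(k_1)$. Put
$$\vartheta=\frac{M\log N}{2N},\qquad W=(b,w)=e^{\vartheta t}(U-\bar U).$$
Then $W(0)=P_{>k_3}U(0)$, and
$$\partial_tW+\mathcal LW=\vartheta W+\mathcal KW+\mathfrak R \tag{6.1}$$
defines a remainder $\mathfrak R$.

Assume that $\|W\|_{\mathcal E}\le N^{-9M/10}$ on some interval $[0,t_*]\subset[0,N]$. We shall prove
$$\|W\|_{\mathcal E}\le N^{C-M}. \tag{6.2}$$
For large $M$, continuity then gives existence and (6.2) on all of $[0,N]$.

Apart from the defect and Taylor errors, each term of $\mathfrak R$ contains a factor $W$ and another factor $U-\bar U$ or $\bar U-B$. Put $\tilde u=u-u_B$. By (2.2) and the composition estimates, $\mathfrak R=(-\tilde u\cdot\nabla b,0)+\mathfrak R'$, where
$$\|\tilde u\|_{L^1B^{\sigma+1}_{p,1}}\|W\|_{\mathcal E}+\|\mathfrak R'\|_{L^1\mathbb B}+\|P_{\le N^2}\mathfrak R\|_{L^1(L^{p/2}\cap L^p)}\le N^{C-9M/5}. \tag{6.3}$$

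### Step 1: two perturbative frequency bands

We claim that
$$\|P_{\le16k_2}W\|_{L^\infty L^p}+\|(P_{\le16Nk_0}-P_{\le N/(16k_0)})W\|_{L^\infty L^p}\le N^{C-M}. \tag{6.4}$$

For the first band, take $P=P_{\le k_3/4}$ and $\mathcal Tg=\int_0^tS(t-s)P\mathcal Kg\,ds$. By Lemma 8, $\mathcal T$ has norm at most $\frac12$ on $\mathcal Y$. It also maps $L^\infty L^p$ to $\mathcal Y$ with norm at most $N^C$, because $P\mathcal Kg\in L^\infty(L^{p/2}\cap L^p)$. Hence $\|\mathcal T^n\|\le N^C2^{-n}$ on $L^\infty L^p$.

Let $W'=e^{-\vartheta t}W$. Since $PW(0)=0$,
$$PW'=\sum_{n\ge0}\mathcal T^n\int_0^tS(t-s)Pe^{-\vartheta s}\mathfrak R\,ds+\sum_{n\ge1}\mathcal T^n(1-P)W'.$$
For $n\le k_0$ the total frequency shift is $O(k_0k_1)\ll k_3$, so $P_{\le16k_2}\mathcal T^n(1-P)=0$. The terms of the second sum with $n>k_0$ contribute $O(N^C2^{-k_0})$. The first sum is $O(N^{C-9M/5})$. Restoring the weight costs $N^{M/2}$, which proves the first bound.

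For the second band, take $P=P_{\le Nk_0^2}-P_{\le N/k_0^2}$. In the original variables its support lies in $k_0^{-2}\le|\xi|\le2k_0^2$. There the eigenvalues of $-\mathcal L$ have real part at most $-ck_0^{-4}$. So the symbol of $S(t)$ and its first two derivatives are $\lessapprox e^{-c'tk_0^{-4}}$, and the same bound holds for $S(t)P$ on $L^p$. This decay dominates the weight.

By (5.2), in those variables $P\mathcal K$ has norm $\lessapprox N^{-\delta}$ on $L^p$. The weighted Duhamel operator composed with $P\mathcal K$ therefore has norm at most $\frac12$ on $L^\infty L^p$. The same series, now for $W$ and including the initial datum, proves the second bound.

### Step 2: frequencies above $Nk_0$

We work in the original variables and use the effective velocity of Hoff and Haspot [13],
$$\mathsf w=w+\nu^{-1}\nabla(-\Delta)^{-1}b.$$
Let $(f_1,f_2)$ be the right side of (6.1) plus $(u\cdot\nabla b,0)$. Then $f_1$ contains no derivative of $b$, and
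$$\partial_tb+u\cdot\nabla b+\nu^{-1}b=f_1-\operatorname{div}\mathsf w,$$
$$\partial_t\mathsf w-\mathcal A\mathsf w=f_2+\nu^{-1}\nabla(-\Delta)^{-1}\big(f_1-u\cdot\nabla b-\operatorname{div}w\big).$$

Apply $P_\lambda$ for $\lambda\ge k_0$. Add a small multiple of $\lambda^\sigma$ times the $L^p$ transport estimate to $\lambda^{\sigma-1}$ times the parabolic estimate, and sum in $\lambda$. The terms on the right are treated as follows.

- The term $\operatorname{div}\mathsf w$ is absorbed by the parabolic gain.
- The term $\nabla(-\Delta)^{-1}\operatorname{div}w$ gains $\lambda^{-2}$ and is absorbed.
- Terms with a coefficient from $B$, including $[u_B\cdot\nabla,P_\lambda]b$, carry a factor $\lessapprox N^{-\delta}$ and involve only neighbouring blocks. The weight term is smaller still.
- The remaining terms are bounded by (6.3), (2.2) and the commutator estimate $\sum_{\lambda\ge1}\lambda^\sigma\|[\tilde u\cdot\nabla,P_\lambda]b\|_p\lesssim\|\tilde u\|_{B^{\sigma+1}_{p,1}}\|b\|_{B^\sigma_{p,1}}$.

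Writing a subscript for the range of blocks in the norm, we obtain
$$\|W\|_{\mathcal E,\,\lambda\ge k_0}\le N^{C-M}+N^{-\delta/2}\|W\|_{\mathcal E,\,\lambda\ge k_0/4}.$$
The blocks $k_0/4\le\lambda<k_0$ are covered by (6.4). So $\|W\|_{\mathcal E,\,\lambda\ge k_0}\le N^{C-M}$.

### Step 3: intermediate frequencies

We return to scale $N$. Let $P=P_{\le N/k_0}-P_{\le k_2}$ and $W^\circ=PW$. Then
$$\partial_tW^\circ+\mathcal LW^\circ=\vartheta W^\circ+\mathcal KW^\circ+f,\qquad f=P\mathfrak R+[P,\mathcal K]W.$$
The commutator involves only frequencies of $W$ covered by (6.4). So $\|f\|_{L^1L^p}\le N^{C-M}$, and (6.2) follows from the next lemma.

**Lemma 10.** $\|W^\circ\|_{L^\infty L^p}\le N^C\big(\|W^\circ(0)\|_p+\|f\|_{L^1L^p}\big)$.

*Proof.* **Localization.** Let $\phi_j$ be the cutoff (A3) for $\mathcal C_j$. Let $\psi_j(x)=\psi((x-Nj)/(Nk_0))$, where $\psi$ is real, $\hat\psi\in C_c^\infty$, and $\psi-1$ vanishes at $0$ to order at least $200/\epsilon$. Fix $j$. Within this proof, write
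$$(\mathfrak a,\mathfrak u)=\psi_jB,\qquad(b,w)=\phi_jW^\circ,\qquad w=\nabla\varphi+v,\qquad\operatorname{div}v=0.$$

Let $\mathcal L_0(a,u)=(\operatorname{div}u,\nabla a)$ and $\beta(t)=\|\psi_jB(t)\|_\infty+\|\psi_j\partial_tB(t)\|_\infty$. Lemma 5 and equation (5.1) give
$$\|\beta\|_{L^2\cap L^\infty}+\|(\partial_t+\mathcal L_0)(\mathfrak a,\mathfrak u)\|_{L^1L^\infty}\lessapprox N^{-\delta},\qquad\|\operatorname{curl}\mathfrak u\|_\infty\lesssim k_1^2/N. \tag{6.5}$$
Indeed, each term of $(\partial_t+\mathcal L_0)(\mathfrak a,\mathfrak u)$ is at least quadratic or has a factor $N^{-1}$.

Define
$$\varrho=1+\mathfrak a,\qquad\mathsf h=1+(H^d)'(\mathfrak a),\qquad\varkappa=(\varrho/\mathsf h)^{1/4},\qquad\mathsf c=(\varrho\mathsf h)^{1/2}.$$
We understand $\varkappa^{\pm1}$ and $\mathsf c$ as their Taylor polynomials of degree $d$ in $\mathfrak a$. Identities such as $\varkappa\varkappa^{-1}=1$ then hold up to $O(N^{-100})$, together with the derivatives we use. All coefficients have spectrum in $|\xi|\le k_2/100$, and all unknowns have spectrum in $k_2/2\le|\xi|\le3N/k_0$.

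The wave action is $\|\zeta\|_2^2$, where
$$\zeta=\zeta_1+i\zeta_2=|D|^{-1/2}(\varkappa^{-1}b)+i|D|^{1/2}(\varkappa\varphi).$$
Put
$$\mathsf E_j=\|(\zeta,v)\|_{L^\infty L^2},\qquad\mathsf D_j=N^{-1/2}\|\nabla(\zeta,v)\|_{L^2L^2},\qquad\tilde{\mathsf D}_j=\sum_{j'}\langle j-j'\rangle^{-10}\mathsf D_{j'},$$
$$\mathsf I_j=\|\phi_jW^\circ(0)\|_2+\|\phi_jf\|_{L^1L^2}.$$
Note that $\|(b,w)\|_{L^2\dot H^{1/2}}\lesssim N^{1/2}\mathsf D_j$.

**The equations.** Write "err" for any sum $g'+g''$ with
$$\|g'\|_{L^2\dot H^{-1}}\lesssim k_0^{-1}N^{-1/2}\tilde{\mathsf D}_j,\qquad\|g''\|_{L^1L^2}\lesssim\mathsf I_j.$$
Since $k_2=k_1^2$, this includes every term whose $L^2$ norm at each time is
$$\lesssim k_1^2N^{-1}\sum_{j'}\langle j-j'\rangle^{-10}\|\phi_{j'}W^\circ\|_2.$$
The following are of that kind:

- the term with $\vartheta$, and the commutators with $\phi_j$;
- the errors from replacing $B$ by $\psi_jB$, and the Taylor errors;
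- the terms $\operatorname{curl}\mathfrak u\times\nabla\varphi$ and $N^{-1}(I^d)'(\mathfrak a)\,b\,\mathcal A\mathfrak u$.

The term $N^{-1}I^d(\mathfrak a)\mathcal Aw$ also contributes only err. In the equation for $\zeta$, its $\dot H^{-1}$ norm is $\lessapprox N^{-1-\delta}\|w\|_{\dot H^{1/2}}$. In the equation for $v$, use $\mathbb P(I^d\nabla\Delta\varphi)=-\mathbb P(\Delta\varphi\,\nabla I^d)$.

We therefore have
$$\partial_tv+\mathbb P(\mathfrak u\cdot\nabla v+v\cdot\nabla\mathfrak u)=\nu_0N^{-1}\Delta v+\text{err}. \tag{6.6}$$
Because $\operatorname{div}v=0$,
$$\operatorname{div}(\mathfrak u\cdot\nabla v)=\operatorname{div}(v\cdot\nabla\mathfrak u-v\operatorname{div}\mathfrak u). \tag{6.7}$$
Up to the terms just discussed, the other two equations are thus
$$\partial_tb+\operatorname{div}(\varrho\nabla\varphi+b\mathfrak u)=-v\cdot\nabla\mathfrak a,$$
$$\partial_t\varphi+\mathsf hb+\mathfrak u\cdot\nabla\varphi=\nu N^{-1}\Delta\varphi-\Delta^{-1}\operatorname{div}(2v\cdot\nabla\mathfrak u-v\operatorname{div}\mathfrak u).$$

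The commutator of $\varkappa$ with the viscous term is err. In terms of $\zeta$, the equations become
$$\begin{aligned}\partial_t\zeta_1&=A_1\zeta_2+\mathsf T^*\zeta_1+C_1v+\text{err},\\ \partial_t\zeta_2&=-A_2\zeta_1-\mathsf T\zeta_2+\nu N^{-1}\Delta\zeta_2+C_2v+\text{err}.\end{aligned} \tag{6.8}$$
Here $C_1v$ and $C_2v$ come from the two right-hand terms containing $v$, and $\|C_iv\|_2\lessapprox\beta\|v\|_2$. The other operators are
$$A_1=-|D|^{-1/2}\varkappa^{-1}\operatorname{div}\varrho\nabla\varkappa^{-1}|D|^{-1/2},\qquad A_2=|D|^{1/2}\mathsf c|D|^{1/2},$$
$$\mathsf T=|D|^{1/2}\big(\mathfrak u\cdot\nabla-\varkappa^{-1}(\partial_t\varkappa+\mathfrak u\cdot\nabla\varkappa)\big)|D|^{-1/2}.$$

**The vortical energy.** Let
$$\Sigma=\operatorname{sym}\nabla\mathfrak u-\tfrac12(\operatorname{div}\mathfrak u)\,\mathrm{Id},\qquad\mathsf M=\big(\nabla^2\Delta^{-1}-\tfrac12\mathrm{Id}\big)P_{>1/N}\mathfrak a.$$
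Riesz transforms cost $O(\log N)$ in $L^\infty$ on the frequencies involved. So $\|\mathsf M\|_{W^{1,\infty}}\lessapprox\beta$, and by (6.5),
$$\|\Sigma+\partial_t\mathsf M\|_\infty\lesssim k_1^3/N+(\log N)\|\partial_t\mathfrak a+\operatorname{div}\mathfrak u\|_\infty.$$
Equation (6.6) gives
$$\frac d{dt}\int\big(\tfrac12|v|^2-\mathsf Mv\cdot v\big)+\frac{\nu_0}N\|\nabla v\|_2^2=-\int(\Sigma+\partial_t\mathsf M)v\cdot v-2\int\mathsf Mv\cdot\partial_tv+\int v\cdot\text{err}.$$

Substitute (6.6) for $\partial_tv$. By (6.7), removing $\mathbb P$ changes the transport term by $\lessapprox\beta\|v\|_2$ in $L^2$. After an integration by parts, the transport terms contribute $\lessapprox\beta^2\|v\|_2^2$. The viscous term contributes $\lessapprox N^{-1-\delta}\|\nabla v\|_2^2$. Using (6.5) and $k_1^3k_2^{-2}\le k_0^{-1}$, we obtain
$$\|v\|^2_{L^\infty L^2}+N^{-1}\|\nabla v\|^2_{L^2L^2}\lesssim\mathsf I_j^2+\mathsf I_j\mathsf E_j+k_0^{-1}(\mathsf E_j^2+\tilde{\mathsf D}_j^2). \tag{6.9}$$

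**The wave action.** The operators $A_i$ are symmetric, so (6.8) gives
$$\frac12\frac d{dt}\|\zeta\|_2^2+\frac\nu N\|\nabla\zeta_2\|_2^2=\operatorname{Re}\int(G\zeta+G'v)\,\zeta+\operatorname{Re}\int\bar\zeta\,\text{err}, \tag{6.10}$$
where $G=\frac12(\mathsf T+\mathsf T^*)-\frac i2(A_1-A_2)$ and $G'=C_1-iC_2$. The first integral contains no $\bar\zeta$. We shall see that this makes it nonresonant.

The first-order parts of $G$ cancel. Indeed, $\varkappa^{-1}\operatorname{div}\varrho\nabla\varkappa^{-1}$ is $\operatorname{div}\mathsf c\nabla$ plus a multiplication operator, up to a Taylor error. With input frequency $\xi$ and output frequency $\xi'$, the coefficients $\mathsf c-1$ and $\mathfrak u$ appear with constant multiples of the symbols
$$\frac{\xi\cdot\xi'-|\xi||\xi'|}{(|\xi||\xi'|)^{1/2}},\qquad\frac{|\xi'|\,\xi-|\xi|\,\xi'}{(|\xi||\xi'|)^{1/2}}.$$
For $|\xi'-\xi|\le k_2/50$, these symbols and their $\xi'$-derivatives are $\lessapprox1$. Expand them in Fourier series in $\xi'-\xi$. It follows that $G\zeta$ and $G'v$ are finite sums of terms $\mathcal M(g,\zeta)$ and $\mathcal M(g,v)$, where $\mathcal M$ is a bilinear spatial Fourier multiplier with
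$$\|\mathcal M(g,\cdot)\|_{L^2\to L^2}\lessapprox\|g\|_\infty.$$
Each $g$ is a polynomial, without constant term, in $\mathfrak a$, $\mathfrak u$, $\partial_t\mathfrak a$ and their spatial derivatives.

Fix $t\le t_*$ and extend $g,\zeta,v$ by zero outside $[0,t]$. We split each of them into two parts.

*Splitting $g$.* We claim that $g=g_\flat+g_\sharp$, where $g_\flat$ has time frequency $|\tau|\le k_2/100$ and
$$\|g_\flat\|_{L^2L^\infty\cap L^\infty L^\infty}+\|g_\sharp\|_{L^1L^\infty}\lessapprox N^{-\delta}.$$
By (6.5), the nonlinear terms of $g$ can be put into $g_\sharp$, and in the linear terms $\partial_t\mathfrak a$ can be replaced by $-\operatorname{div}\mathfrak u$. It remains to bound $\mathfrak B=\big(1-\chi(200|D_t|/k_2)\big)1_{[0,t]}(\mathfrak a,\mathfrak u)$. On these time frequencies, $\partial_t^{-1}$ is convolution with a kernel of $L^1$ norm $O(1/k_2)$. So
$$\|\mathfrak B\|_{L^1L^\infty}\lesssim k_2^{-1}\Big(k_1\|\mathfrak B\|_{L^1L^\infty}+\|(\partial_t+\mathcal L_0)(\mathfrak a,\mathfrak u)\|_{L^1L^\infty}+\|\beta\|_\infty\Big),$$
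where the last term accounts for the two jumps. Absorbing the first term proves the claim.

*Splitting $\zeta$ and $v$.* Let $\zeta_\sharp$ be the part of $\zeta$ with $|\tau+|\xi||\ge|\xi|/10$. Let $v_\sharp$ be the part of $v$ with $|\tau|\ge|\xi|/10$. By (6.5), (6.6) and (6.8), each of $(\partial_t+i|D|)\zeta$ and $\partial_tv$ is the sum of

- a term of $L^2\dot H^{-1}$ norm $\lessapprox\mathsf E_j+\tilde{\mathsf D}_j$, and
- an $L^2$-valued measure in time of mass $\lesssim\mathsf E_j+\mathsf I_j$.

Dividing by the symbols and using Plancherel,
$$\|\zeta_\sharp\|_{L^2_{t,x}}+\|v_\sharp\|_{L^2_{t,x}}\lessapprox\mathsf E_j+\tilde{\mathsf D}_j+\mathsf I_j.$$

Now let $f_1$ be $\zeta$ or $v$. The time frequencies of $g_\flat$, $f_1-f_{1\sharp}$ and $\zeta-\zeta_\sharp$ have a strictly negative sum whenever their spatial frequencies sum to zero. So their joint contribution vanishes, and
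$$\iint\mathcal M(g,f_1)\zeta=\iint\Big(\mathcal M(g_\sharp,f_1)\zeta+\mathcal M(g_\flat,f_{1\sharp})\zeta+\mathcal M(g_\flat,f_1)\zeta_\sharp-\mathcal M(g_\flat,f_{1\sharp})\zeta_\sharp\Big).$$
By Hölder's inequality in time, this is $\lessapprox N^{-\delta}(\mathsf E_j+\tilde{\mathsf D}_j+\mathsf I_j)^2$.

To obtain dissipation for $\zeta_1$, add $\frac\nu{2N}\langle\zeta_1,|D|\zeta_2\rangle$ to the energy in (6.10). This quantity is $O(k_0^{-1}\|\zeta\|_2^2)$. By (6.8), apart from err terms, its derivative is
$$\frac\nu{2N}\big(\|\nabla\zeta_2\|_2^2-\|\nabla\zeta_1\|_2^2\big)+O\big(k_0^{-1}N^{-1}\|\nabla(\zeta,v)\|_2^2\big).$$
Thus (6.9) also holds with $\zeta$ in place of $v$.

**Summation.** Adding the two estimates gives
$$\mathsf E_j+\mathsf D_j\lesssim\mathsf I_j+k_0^{-1/2}\tilde{\mathsf D}_j.$$
The sequence $\mathsf D_j$ belongs to $\ell^p$, because $W^\circ\in L^\infty L^p$ has bounded spectrum. Take $\ell^p$ norms and absorb the last term. By the inequalities of Hölder and Bernstein, passing between these localized norms and $L^p$ costs at most $N^C$. ∎

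### Step 4: conclusion

We have proved (6.2) on $[0,N]$. Together with (5.2), it gives Proposition 3(a).

Since $e^{\vartheta N}=N^{M/2}$, we have $\|(U-\bar U)(N)\|_{\mathbb B}\le N^{C-3M/2}$. Together with (5.3) at $t=N$, this gives (b).

For (c), Corollary 9 decomposes the increment of $\bar U$. At frequencies $|\xi|<k_4$, the increment of $U-\bar U$ equals
$$\int_0^NS(N-s)P_{\le k_4}e^{-\vartheta s}(\mathcal KW+\mathfrak R)\,ds.$$
By (2.2), (2.3), (6.2) and (6.3), this is $O(N^{C-M})$ in $L^{p/2}$, and hence in $\dot B^{\sigma-1}_{p,\infty}$. We add it to $G^2$. This proves Proposition 3, and with it Theorem 1. ∎
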